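\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{proposition}{section}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ptr}{ptr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\xc}[1]{\langle #1\rangle}

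\begin{document}

\title{The quantum exceptional series does not exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Morrison, Snyder, and Thurston found a two-parameter skein relation which specializes to a relation for the adjoint representation of each exceptional quantum group, and conjectured that it defines a two-variable invariant of knotted trivalent graphs. We disprove this conjecture: at generic parameters the relation forces the empty diagram to vanish. We first develop a skein theoretic form of restriction to a Levi subgroup, whose hypotheses are open conditions that can be checked on $E_8$, $E_7$, and $E_6$. We then restrict three times, and reach a spinor object for an orthogonal group of generic rank which cannot exist.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether the exceptional quantum groups belong to a single two-parameter family. Deligne \cite{De} conjectured that the adjoint representations of $A_1$, $A_2$, $G_2$, $D_4$, $F_4$, $E_6$, $E_7$, $E_8$ are specializations of one object in a one-parameter family of symmetric tensor categories (see also Cvitanovi\'c \cite{Cv} and Vogel \cite{Vo}). Morrison, Snyder, and Thurston \cite{MST} found the quantum counterpart. It is a deformation of the Jacobi identity with two parameters $v$ and $w$, called the quantum exceptional relation. They conjectured that it defines a two-variable invariant, which would be to the exceptional groups what the HOMFLY and Kauffman polynomials are to the classical ones, and they computed the value that this invariant would take on all prime knots with at most $12$ crossings.

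Such a conjecture requires the relations to be consistent. We show that they are not. The relations are recalled in Definition \ref{def:exc}.

\begin{theorem}\label{thm:main}
Over the field $\QQ(v,w)$, the quantum exceptional relations imply that the empty diagram is zero.
\end{theorem}

We assume neither semisimplicity nor finite dimensionality of Hom spaces, and we do not assume that closed diagrams can be evaluated. A derivation of $1=0$ involves only finitely many denominators, which gives the following.

\begin{corollary}\label{cor:main}
There is a nonzero Laurent polynomial $\Pi$ with rational coefficients such that $\Pi(v,w)=0$ whenever the quantum exceptional relations hold in a nonzero ribbon category over a field of characteristic zero.
\end{corollary}

The closest earlier results that we know concern symmetric categories and the first two rows of the magic square. Thurston \cite{Th} found by computer that the $F_4$ and $E_6$ families have finitely many points, and Westbury \cite{Wb1} has recently given certified computer proofs. For the exceptional series itself the available computations concern low tensor powers \cite{MST,Wb2} and uniform dimension formulas \cite{LM}. It is shown in \cite{MST} that a slight strengthening of Deligne's conjecture would solve the quantum relations in power series, with generic parameters, so Theorem \ref{thm:main} refutes that statement as well. There is no evident implication in the other direction, because a generic solution could have poles along the classical locus. Our proof uses no computer calculation.

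We take our method from Snyder and Spencer \cite{SS}. They classify deformations by running a skein theoretic argument over a local ring, where its nondegeneracy hypotheses only need to be checked on the special fibre. We use the local ring of the $E_8$ curve in the $(v,w)$-plane. The open condition is that certain projectors, the clasps, have nonzero trace. It allows us to adjoin a highest weight vector to the category, and to pass to a braided category playing the role of a Levi subgroup. Doing so three times imitates the branchings
\[
248\supset 56,\qquad 56\supset 27,\qquad 27=1\oplus16\oplus10 .
\]
Generically the last summand has infinitely many nonzero exterior powers, and this is incompatible with its Clifford action on the middle summand.

Several ingredients have known models. This chain of representations is prominent in \cite{DG,LM}. Clasps are those of Jones, Wenzl, and Kuperberg \cite{Ku}. Lemma \ref{lem:premet} is a braided form of Premet's identity for extremal elements (see \cite{CSUW}), and condition (M) below is of the kind studied by Marin \cite{Ma2}. For a skein theoretic treatment of parabolic restriction in type $A$, see \cite{GG}.

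Section \ref{sec:background} fixes conventions and recalls the relations. Section \ref{sec:restriction} constructs the restriction. Section \ref{sec:clasps} verifies its hypotheses by deforming from $E_8$, $E_7$, and $E_6$. Section \ref{sec:descent} carries out the first two restrictions, and Section \ref{sec:end} derives the contradiction from the third.

\section{Background}\label{sec:background}

\subsection{Braided categories}

Let $F=\QQ(v,w)$, and let $\cO\subset F$ be the localization of $\QQ[v^{\pm1},w^{\pm1}]$ at the prime $(vw^5-1)$. Put
\[
a=w^2,\qquad t=v^2/w^2,\qquad \mu=-v^6=-(at)^3,\qquad h(z)=(z-a)(z+1).
\]
To \emph{specialize} an element of $\cO$ is to set $w=q$ and $v=q^{-5}$, so that $a=q^2$, $t=a^{-6}$, and $\mu=-a^{-15}$. The units of $\cO$ are the elements with nonzero specialization.

Unless we say otherwise, a category is essentially small, linear over $\cO$ or $F$, additive, idempotent complete, braided, and pivotal. A \emph{scalar} is a multiple of the identity by an element of the base ring. We write $c$ for the braiding and $c^2_{A,B}=c_{B,A}c_{A,B}$. Partial traces $\ptr$ and dimensions are taken on the right. The twist $\theta_A=\ptr(c_{A,A})$ is natural and satisfies $\theta_{A\otimes B}=c^2_{A,B}(\theta_A\otimes\theta_B)$. In particular, over $F$ there are no nonzero maps between objects whose twists are different scalars. Our categories need not be ribbon, so $\theta_A$ and $\theta_{A^*}$ may differ. If $\theta_{A^*}$ is a scalar, then $\ptr(c_{A,A}^{-1})=\theta_{A^*}^{-1}$.

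Given an object $U$, we write $\sigma=c_{U,U}$, we write $\sigma_i$ for the braid generators on $U^{\otimes n}$, and we write $\Omega_n$ for the full twist braid. For $Z\in\End(U^{\otimes2})$ put $Z_1=Z\otimes1$ and $Z_2=1\otimes Z$. With $\Delta=\sigma_1\sigma_2\sigma_1$ we have
\[
\Omega_3=\Delta^2=c^2_{U,U\otimes U}\,\sigma_2^2 .
\]
We say that $U$ \emph{has eigenvalues} $z_1,\dots,z_r$ if $\prod(\sigma-z_i)=0$. The differences $z_i-z_j$ will always be units, so there are spectral projections $p_z$, with images $T_z$. A \emph{line} for $U$ is an invertible object $\lambda$ such that $\theta_\lambda$, $c^2_{\lambda,\lambda}$, and $c^2_{U,\lambda}$ are scalars. The lines that we meet also have scalar double braidings with each other.

\subsection{The quantum exceptional relation}

Put $s_k=v^k-v^{-k}$, $\{k\}=v^k+v^{-k}$, and $u=w^2/v+v/w^2$. The elements
\[
\alpha=\{1\}-u,\qquad b=s_3(u+\{5\}),\qquad d=\{2\}(u-\{11\})/\alpha
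\]
are units of $\cO$.

\begin{definition}\label{def:exc}
Let $X$ be a symmetrically self-dual object of a ribbon category, with a rotationally invariant vertex $m\colon X\otimes X\to X$. Let $m^*\colon X\to X\otimes X$ be the rotated vertex, and put
\[
E=\mathrm{cup}\circ\mathrm{cap},\qquad I=m^*m,\qquad H=(1\otimes m)(m^*\otimes1)=(m\otimes1)(1\otimes m^*).
\]
We call $X$ \emph{exceptional} if
\[
\dim X=d,\quad mm^*=b,\quad m\circ\mathrm{cup}=0,\quad \mathrm{cap}\circ\sigma=\mu^2\,\mathrm{cap},\quad m\sigma=\mu m,
\]
and
\begin{equation}\label{eq:jacobi}
v^{-3}\sigma H+vI-v^{-1}H+\alpha(\sigma+v^{-4}+v^4E)=0 .
\end{equation}
\end{definition}

These are the relations of \cite{MST}, up to conventions for the crossing and the normalization of the vertex. Note that $\theta_X=\mu^{-2}$. The following consequences are also due to \cite{MST}. We rederive them in our conventions.

\begin{lemma}\label{lem:fourbox}
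An exceptional object satisfies
\begin{equation}\label{eq:crossing}
(\{2\}-1)(\sigma-\sigma^{-1})=H-I+\alpha s_1(1-E).
\end{equation}
It has eigenvalues $a,-1,t,\mu,\mu^2$, with $p_\mu=I/b$ and $p_{\mu^2}=E/d$.
\end{lemma}

\begin{proof}
Multiplying \eqref{eq:jacobi} on the left by $I$ gives $IH=\tau I$, where $\tau=s_6-\alpha(s_3+s_1)$. Let $r$ be rotation by a quarter turn, and put $R(Z)=\sigma\, r(Z)$. Up to framing, $R^3$ is a full twist of three of the four legs, so it is a scalar. We find $R^3=\mu^2$ and
\[
R\colon\quad 1\mapsto\mu^2E,\quad E\mapsto\sigma,\quad\sigma\mapsto1,\quad H\mapsto\mu I,\quad I\mapsto\sigma H,\quad\sigma H\mapsto\mu H.
\]
The square $H^2$ is fixed by $r$. Multiplying \eqref{eq:jacobi} on the right by $v^3H$ gives
\[
(v^2-R)(H^2)=v^4\tau I+\alpha(v^3\sigma H+v^{-1}H+v^7bE).
\]
Apply $R^2+v^2R+v^4$. The left side becomes a multiple of $H^2$, so the new right side $G$ is fixed by $r$. After eliminating $\sigma H$ from $G$ by \eqref{eq:jacobi}, the equation $G=r(G)$ is $\alpha v^9s_6$ times \eqref{eq:crossing}.

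Now $I/b$ and $E/d$ are orthogonal idempotents commuting with $\sigma$. On their complement, eliminating $H$ between \eqref{eq:jacobi} and \eqref{eq:crossing} gives
\[
(\sigma+1)\bigl((\sigma-v^2)(\sigma-1)+\alpha v\sigma\bigr)=0,
\]
and the second factor is $(\sigma-a)(\sigma-t)$.
\end{proof}

Thus $\cO[\sigma]$ is spanned by $1,\sigma,\sigma^{-1},I,E$, and also by $1,\sigma,\sigma H,I,E$. It contains $H$, it is stable under rotation, and $\ptr$ maps it into $\cO$.

\subsection{Three strands}

\begin{lemma}\label{lem:hecke}
Let $\xi$ be an element of an $\cO[B_3]$-module with $\sigma_1\xi=a\xi$ and $h(\sigma_2)\xi=0$. Then $h(\sigma_1)$ and $h(\sigma_2)$ vanish on the submodule generated by $\xi$, and $\Delta^2$ acts on $(\sigma_2-a)\xi$ by $a^3$.
\end{lemma}

\begin{proof}
Put $\xi'=\sigma_2\xi$ and $\xi''=\sigma_1\xi'=a^{-1}\Delta\xi$. Conjugation by $\Delta$ exchanges the generators, so $\sigma_2\xi''=a\xi''$ and $h(\sigma_1)\xi''=0$. Hence the span of $\xi,\xi',\xi''$ is a submodule killed by both $h(\sigma_i)$. It is a quotient of the permutation module of the Hecke algebra. That module is the sum of the character $\sigma_i\mapsto a$ and a two-dimensional module on which $\Delta^2=a^3$.
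\end{proof}

We also need the cubic Hecke algebra $\cH$, the quotient of $\cO[B_3]$ by $(\sigma_1-z)(\sigma_1-z')(\sigma_1-z'')$. We use the following facts \cite{BM,Ma1,TW}. The algebra $\cH$ is free of rank $24$. Suppose that $z-z'$, $z^2-zz'+z'^2$, and $z^2+z'z''$ are units for every ordering of the roots. Then $\cH$ is a product of seven matrix algebras over $\cO$, called blocks. (This is known over the residue field, and lifts by Nakayama's lemma.) There is one block for each nonempty subset of the roots, and $\sigma_1$ has those roots as simple eigenvalues in it. On the blocks of sizes $1$, $2$, $3$, the element $\Delta^2$ acts by
\begin{equation}\label{eq:blocks}
z^6,\qquad -(zz')^3,\qquad (zz'z'')^2 .
\end{equation}
The conditions hold for the roots $a,-1,at$ and for the roots $a,-1,a^2t$.

\subsection{The special fibre}\label{sec:special}

Let $U$ be the module of dimension $248$, $56$, or $27$ for the quantum group of type $E_8$, $E_7$, or $E_6$, over an algebraic closure of $\QQ(q)$. We call these the three \emph{models}, and regard their categories as $\cO$-linear by specialization. Let $\omega$ be the highest weight, with roots of square length $2$. We place $U$ in degree one of the category of $\mathbb Z$-graded modules, and multiply the braiding between degrees $i$ and $j$ by $q^{(2-(\omega,\omega))ij}$.

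The first model is exceptional \cite{MST}. The remaining facts follow from the standard formulas for twists, quantum dimensions, and Hopf links \cite{BK}. The second model has eigenvalues $a,-1,at,a\mu$, and the third has eigenvalues $a,-1,a^2t$. All eigenvalues of $\Omega_n$ are powers of $q$, and every nonzero module has nonzero dimension. Summing over the weights $\nu$ of $U$ with multiplicity, put
\[
D^{(i)}_U=\sum_{(\omega,\omega-\nu)=i}a^{-\mathrm{ht}(\omega-\nu)},\qquad D_U=\sum_iD_U^{(i)} .
\]
Then $a\dim U=D_U\theta_U$, and $\ptr(c^2_{U^{\otimes n},U})$ acts on the summand of highest weight $n\omega$ by
\begin{equation}\label{eq:hopf}
\dim U\cdot\sum_i a^{(2-i)n}D_U^{(i)}/D_U .
\end{equation}
The weights with $i=1$ in each of the first two models restrict to the weights of the next model. Hence
\begin{equation}\label{eq:branch}
aD^{(1)}_{248}=D_{56},\qquad aD^{(1)}_{56}=D_{27}.
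\end{equation}

\section{Restriction to a Levi subgroup}\label{sec:restriction}

\subsection{Adjoining a highest weight vector}

Fix an object $U$ of a category $\cC$ and a unit $\kappa$. We will allow $U$-strands to begin at a dot which slides over all strands, and to end at a dot which slides under them. Let $\cC^+$ be obtained from $\cC$ by freely adjoining an invertible object $\ell$ with $c_{\ell,\ell}=\kappa^{-1}$ and trivial double braiding with $\cC$.

\begin{lemma}\label{lem:slab}
There is a monoidal category $\cS$, not necessarily braided, with a monoidal functor $\cC^+\to\cS$ which is the identity on objects, and with morphisms $x\colon\ell\to U$ and $y\colon U\to\ell$ such that
\begin{equation}\label{eq:slide}
c_{U,Z}(x\otimes1)=(1\otimes x)c_{\ell,Z},\qquad (y\otimes1)c_{Z,U}=c_{Z,\ell}(1\otimes y)
\end{equation}
for all $Z$. For a morphism $g\colon U^{\otimes k}\otimes Z\to U^{\otimes l}\otimes Z'$ of $\cC$, the morphism
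\[
[g]=(y^{\otimes l}\otimes1)\,g\,(x^{\otimes k}\otimes1)
\]
vanishes if and only if $g$ is a sum of terms $g'(\sigma_i-\kappa)$ with $i<k$ and $(\sigma_j-\kappa)g'$ with $j<l$.
\end{lemma}

\begin{proof}
The object $N=\ell^{-1}\otimes U$ has self-braiding $\kappa^{-1}\sigma$. In the category of linear presheaves on $\cC^+$, form the algebras of braid group coinvariants
\[
A=\bigoplus_k(N^{*\otimes k})_{B_k},\qquad A'=\bigoplus_l(N^{\otimes l})_{B_l}.
\]
Each is commutative for both the braiding and its reverse. Give $A$ the half-braiding in which it passes over other objects, and $A'$ the one in which it passes under them. They then centralize each other, so $A'\otimes A$ is a commutative algebra in the Drinfeld center. Let $\cS$ be its monoidal category of free modules, so that $\Hom_\cS(Z,Z')=\Hom(Z,A'\otimes A\otimes Z')$. The generators of $A$ and $A'$ give morphisms $\one\to N$ and $N\to\one$, which we tensor with $\ell$ to get $x$ and $y$. The choice of half-braidings gives \eqref{eq:slide}. The last claim is the definition of coinvariants.
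\end{proof}

Equation \eqref{eq:slide} implies $\sigma(x\otimes x)=\kappa\,x\otimes x$ and $(y\otimes y)\sigma=\kappa\,y\otimes y$. Define $f\in\End_\cS(\one)$ by $yx=\id_\ell\otimes f$. It does not pass through strands, so it gives two commuting natural endomorphisms $f_l=f\otimes\id$ and $f_r=\id\otimes f$. Transposition exchanges them. By \eqref{eq:slide} we have $f_r=\kappa^2f_l$ on $\ell$, and for $Z\in\cC$,
\begin{equation}\label{eq:flfr}
[\id_{U\otimes Z}]=\id_\ell\otimes f_l,\qquad [c^2_{U,Z}]=\id_\ell\otimes f_r .
\end{equation}
Moving an $\ell$-strand past a dot or another strand multiplies a diagram by a power of $\kappa$. We therefore omit these strands from statements about spans and ideals.

\begin{definition}
A \emph{clasp} $P_k\in\End(U^{\otimes k})$ for the eigenvalue $\kappa$ is a linear combination of braids which takes the value $1$ under $\sigma_i\mapsto\kappa$ and satisfies $\sigma_iP_k=P_k\sigma_i=\kappa P_k$ for all $i$.
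\end{definition}

Clasps are idempotents. When they exist, Lemma \ref{lem:slab} says that $[g]=0$ if and only if $(P_l\otimes1)g(P_k\otimes1)=0$. In particular, \emph{if all the clasps exist and are nonzero, then $f$ is not nilpotent}.

\subsection{Flags}

For the rest of this section, $\kappa=a$, the twist $\theta_U$ is an invertible scalar, and $U$ has eigenvalues $a$, $-1$, and finitely many others, which we call \emph{extra}.

For $g\colon U^{\otimes(k+1)}\to Z$ in $\cC$, write $\xc g=g(x^{\otimes k}\otimes1)$. Suppose we are given finitely many such $g$, each with a nonnegative integer called its level. Let $\cJ_i$ be the span of the morphisms $\xc{\varphi(1^{\otimes n}\otimes g)}$, where $g$ has level at least $i$, $n\ge0$, and $\varphi$ is any morphism of $\cC$.

\begin{definition}
Such a collection is a \emph{flag} for $U$ if the following hold.
\begin{enumerate}
\item[(F1)] The only member of level $0$ is $\id_U$, the only member of level $1$ is $p_{-1}\colon U^{\otimes2}\to T_{-1}$, and $p_z$ is a member for every extra $z$.
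\item[(F2)] If $g\colon U^{\otimes(k+1)}\to Z$ has positive level, then $k\ge1$ and $\theta_Z=\beta_g\theta_U^{k+1}$, where $\beta_g\in\cO$ specializes to a nonpositive power of $a$.
\item[(F3)] If $g\colon U^{\otimes(k+1)}\to Z$ has level $i$, then
\[
c^2_{U,Z}\xc{1\otimes g}\equiv a^{2k+2-i}\xc{1\otimes g}\pmod{\cJ_{i+1}}.
\]
\end{enumerate}
\end{definition}

In levels $0$ and $1$, condition (F3) follows from (F1). For level $0$, use the spectral decomposition of $\sigma^2$. For level $1$, apply Lemma \ref{lem:hecke} to $\xc{\id_{U^{\otimes3}}}$ modulo $\cJ_2$.

\begin{lemma}\label{lem:claspsexist}
Suppose that $U$ has a flag, both in $\cC$ and in the category with all arrows reversed. Then all clasps exist, and
\[
P_{k+1}=(P_k\otimes1)\,Q_k(\Omega_{k+1}),
\]
where the polynomial $Q_k$ has coefficients in $\cO$ and depends only on the numerical data of the two flags.
\end{lemma}

\begin{proof}
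Let $g\colon U^{\otimes(j+1)}\to Z$ have level $i\geq1$, and let $k=j+n$. By naturality of the twist,
\[
(1^{\otimes n}\otimes g)\,\Omega_{k+1}=\beta_g\,c^2_{U^{\otimes n},Z}\,(\Omega_n\otimes g).
\]
This double braiding is a product of $n$ conjugates of $c^2_{U,Z}$ by braids on the first $n$ strands. Those braids act on $\xc{1^{\otimes n}\otimes g}$ by scalars. So, modulo $\cJ_{i+1}$, precomposing with $\Omega_{k+1}$ multiplies $\xc{\varphi(1^{\otimes n}\otimes g)}$ by
\[
\beta_g\,a^{n(n-1)+(2j+2-i)n}=\beta_g\,a^{-j(j+1)-in}\cdot a^{k(k+1)} .
\]
By (F2), this differs from $a^{k(k+1)}$ by a unit. Hence there is a polynomial $Q_k$ with $Q_k(a^{k(k+1)})=1$ such that precomposing with $Q_k(\Omega_{k+1})$ kills the part of $\cJ_1$ of degree $k$ in $x$.

Suppose that $P_k$ exists, and define $P_{k+1}$ as in the statement. Since $\xc{\sigma_k-a}\in\cJ_1$, we get $(\sigma_k-a)P_{k+1}=0$. After multiplying $Q_k$ by the polynomial from the reversed category, we also get $P_{k+1}(\sigma_k-a)=0$. The other conditions hold because $\Omega_{k+1}$ is central.
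\end{proof}

\subsection{The restricted category}\label{sec:levi}

In this subsection $\cC$ is $F$-linear, and $U$ has a flag and nonzero clasps. We replace $\cC$ by the full subcategory generated by $U$, $U^*$, and a given collection of lines. We assume that the extra eigenvalues are, up to sign, monomials in $a$ and $t$ of distinct positive degrees in $t$.

Invert $f_l$ in $\cS$ and complete under idempotents. The result is nonzero because $f$ is not nilpotent. Put $K=f_l^{-1}f_r$. Composing (F3) with $y\otimes1$, and using $K=a^2$ on $\ell$, shows that for $g$ of level $i$,
\[
\xc g\,(K_U-a^{2-i})\ \text{ lies in the left ideal generated by the $\xc{g'}$ of level $>i$.}
\]
Hence $\prod_i(K_U-a^{2-i})=0$. It follows that $f_r$ is invertible on $U$, and by transposition on $U^*$. By \eqref{eq:flfr} it is invertible on lines. So the tensor product extends to the localization, and $K$ is a diagonalizable monoidal automorphism of the identity functor. We call its eigenvalues \emph{weights}. A line $\lambda$ has the single weight $c^2_{U,\lambda}$.

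Write $U=\bigoplus_{i\ge0}U_i$, where $U_i$ has weight $a^{2-i}$, and let $\pi_i$ be the projections. The displayed statement has three consequences.
\begin{enumerate}
\item If $g$ has level $i$, then $\xc g\prod_{j\ge i}(K-a^{2-j})=0$, so $\xc g$ vanishes on $U_j$ for $j<i$.
\item The product $\prod_{j<i}(K-a^{2-j})$, and hence $\sum_{j\ge i}\pi_j$, lies in the left ideal generated by the $\xc g$ of level at least $i$.
\item The map $x\colon\ell\to U_0$ is an isomorphism. Indeed $yx$ is invertible, and $[\sigma-a]=xy-af_l$ vanishes on $U_0$ by (1).
\end{enumerate}

Each $\xc g$ slides over other strands. So (1) and (2) show that $c_{U,Z}$ and its inverse are \emph{triangular}: they can only multiply the weight of the over-strand by a nonnegative power of $a$. This property passes to duals, tensor products, and summands, and it is trivial for lines. Therefore every braiding in $\cC$ is triangular. Let $c'$ be the part of $c$ that preserves the weight of each strand. The diagonal part of a product of triangular maps is the product of their diagonal parts, so $c'$ is invertible and satisfies the hexagon identities.

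\begin{definition}
The \emph{restriction} $\cC'$ of $\cC$ along $U$ is the idempotent completion of the following category. Its objects are those of $\cC$. Its morphisms are those morphisms of the localization of $\cS$ with respect to which $c'$ and the pivotal structure are natural.
\end{definition}

Thus $\cC'$ is a nonzero pivotal category with braiding $c'$. It contains the morphisms of $\cC$, the weight projections, and the inverse of any of its morphisms which is invertible in the localization. We write $\theta'$ for its twist.

By (3), $U_0$ is invertible. By \eqref{eq:flfr}, \emph{the double braiding in $\cC'$ of $U_0$ with a weight space is its weight}. Lines keep their twists and double braidings. On the highest weight space of an object $Z$ of $\cC$ we have $c_{Z,Z}=c'_{Z,Z}$, so
\begin{equation}\label{eq:toptwist}
\theta'=\theta_Z\quad\text{on the highest weight space of }Z.
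\end{equation}

We call $\bigoplus_{i+j=n}U_i\otimes U_j$ the $n$th \emph{layer} of $U\otimes U$. It is preserved by $\sigma$. Let $T_z^{(n)}$ be the part of $T_z$ in this layer.

\begin{proposition}\label{prop:restrict}
In $\cC'$ the following hold, where $z$ ranges over the extra eigenvalues.
\begin{enumerate}
\item[(a)] The object $U_1$ has eigenvalues $a$, $-1$, and the $az$. Its $az$-eigenspace is isomorphic to $T_z^{(2)}$, by the projection $T_z^{(2)}\to U_1\otimes U_1$.
\item[(b)] We have $U_0\otimes U_2\cong\bigoplus_zT_z^{(2)}$.
\item[(c)] The twists of $U_0$, $U_1$, and $T^{(2)}_z$ are $\theta_U$, $a^{-1}\theta_U$, and $z^2\theta_U^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
On layer $0$ we have $\sigma=a$. By (1), $h(\sigma)$ vanishes on $U_0\otimes U_1$. It therefore vanishes on the image $U_1\otimes U_0$ of this object under $\sigma$, and so on all of layer $1$. Thus the extra $T_z$ begin in layer $2$. Moreover $\sigma-a$ embeds $U_0\otimes U_1$ as a summand of $T_{-1}^{(1)}$. Now (c) follows from \eqref{eq:toptwist}.

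Define $\Gamma\in\End_{\cC'}(U)$ by $(1\otimes\pi_0)\sigma(1\otimes\pi_0)=\Gamma\otimes\pi_0$. Then $\Gamma=a$ on $U_0$, and the relation $h(\sigma)=0$ in layer $1$ gives $\Gamma=a-1$ on $U_1$. On layer $2$, ordered as $U_0\otimes U_2$, $U_1\otimes U_1$, $U_2\otimes U_0$, triangularity gives
\[
\sigma=\begin{pmatrix}0&0&c'\\0&\sigma'&\gamma\\c'&\beta&\delta\end{pmatrix},\qquad \sigma'=c'_{U_1,U_1},\quad\delta=\Gamma\otimes1,\quad c'^2=1 .
\]
Let $\xi=(\xi_0,\xi_1,\xi_2)$ be a morphism from any object to $T_z^{(2)}$. Then
\begin{equation}\label{eq:eigen}
c'\xi_2=z\xi_0,\qquad\sigma'\xi_1+\gamma\xi_2=z\xi_1,\qquad z^{-1}\xi_2+\beta\xi_1+\delta\xi_2=z\xi_2 .
\end{equation}
Since $T_z$ has no higher weight, $\sigma_1\sigma_2$ maps $T_z^{(2)}\otimes U_0$ into $U_0\otimes T_z^{(2)}$. Projecting the third strand to $U_0$ shows that $\sigma(1\otimes\Gamma)\xi$ lands in $U_0\otimes U_2$. That is,
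\begin{equation}\label{eq:top}
(a-1)\sigma'\xi_1+a\gamma\xi_2=0,\qquad (a-1)\beta\xi_1+(z^{-1}+a)\delta\xi_2=0 .
\end{equation}
Equations \eqref{eq:eigen} and \eqref{eq:top} give $\sigma'\xi_1=az\xi_1$. They also show that $\xi=0$ if either $\xi_0=0$ or $\xi_1=0$. So both projections $T_z^{(2)}\to U_0\otimes U_2$ and $T_z^{(2)}\to U_1\otimes U_1$ are monomorphisms.

On this layer $h(\sigma)$ factors through $T=\bigoplus_zT_z^{(2)}$. Its $(0,0)$, $(1,0)$, and $(1,1)$ entries are $1-a$, $\gamma c'$, and $h(\sigma')+\gamma\beta$. The first entry shows that $T\to U_0\otimes U_2$ is a split epimorphism. It is also a monomorphism, since the summands of $T$ have distinct twists. This proves (b). The other two entries show that $\gamma$, and then $h(\sigma')$, factor through $T\to U_1\otimes U_1$. Hence $h(\sigma')\prod_z(\sigma'-az)=0$, and the map from $T_z^{(2)}$ to the $az$-eigenspace is a split epimorphism. This proves (a).
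\end{proof}

\section{Deforming the clasps}\label{sec:clasps}

We now describe three types of objects, one for each model, and show that each has a flag and nonzero clasps.

\subsection{Exceptional objects}

\begin{lemma}\label{lem:premet}
Let $X$ be exceptional. Then $p_{t,2}\,\sigma_1(1\otimes m^*)p_a=0$, and
\begin{equation}\label{eq:premet}
h(\sigma)(1\otimes m)\,p_{a,1}=(1-a)\mu\;m^*(1\otimes\mathrm{cap})\,p_{a,1}.
\end{equation}
\end{lemma}

\begin{proof}
Put $g=(1\otimes m^*)p_a$ and $g'=(m^*\otimes1)p_a$. Naturality gives $\sigma_2\sigma_1g=ag'$ and $\sigma_2^{-1}\sigma_1^{-1}g=a^{-1}g'$. Write \eqref{eq:crossing} as $\sigma-\sigma^{-1}=A(H-I)+B(1-E)$. Then $Hp_a=\eta p_a$, where $A\eta+B=a-a^{-1}$. By planar isotopy,
\[
H_1g=H_2g',\qquad I_1g=\eta g',\qquad I_2g'=\eta g,\qquad E_1g=E_2g'=0 .
\]
Apply \eqref{eq:crossing} to the first two strands of $g$ and to the last two strands of $g'$, and subtract. We get
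\[
(1+a^{-1})\sigma_1g-(1+a)\sigma_1^{-1}g=(a-a^{-1})(g-g').
\]
Since $\sigma_1g'=\mu g'$, this says $h(\sigma_1)g=(1-a)\mu g'$. Bending down the third strand gives \eqref{eq:premet}.

It also follows that $p_{t,1}g=0$. As $\Delta g=a\mu g'$, we get $p_{t,2}g'=0$. The first claim follows because $\sigma_1g=a\sigma_2^{-1}g'$.
\end{proof}

\begin{lemma}\label{lem:flag248}
An exceptional object has a flag, consisting of $\id$ in level $0$, $p_{-1}$ in level $1$, $p_t$ and $p_\mu$ in level $2$, $p_{-1}(1\otimes m)$ in level $3$, and $p_{\mu^2}$ in level $4$.
\end{lemma}

\begin{proof}
We may replace $p_\mu$ by $m$ and $p_{\mu^2}$ by the cap. Condition (F2) holds, with $\beta_g=z^2$ for $g=p_z$ and $\beta_g=\mu^2$ in level $3$. Condition (F3) is clear for the cap.

By \eqref{eq:premet} we have $h(\sigma)\xc{1\otimes m}\in\cJ_4$. Hence $(\sigma-a)\xc{1\otimes m}\in\cJ_3$, which gives (F3) for $m$. Applying Lemma \ref{lem:hecke} to $\xc{1\otimes1\otimes m}$ modulo $\cJ_4$ gives (F3) in level $3$.

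For $p_t$, put $G(Z)=\xc{p_{t,2}\sigma_1Z_2p_{a,1}}$. Then $G(1)=a\xc{1\otimes p_t}$ and $G(\sigma^2)=a^{-1}c^2\xc{1\otimes p_t}$, so we must show that $G(\sigma^2-1)\in\cJ_3$. By \eqref{eq:crossing}, $\sigma^2-1$ is a combination of $\sigma$, $\sigma H$, $E$, and $I$. We have
\[
G(\sigma Z)=\sigma_1\sigma_2\xc{p_{t,1}Z_2p_{a,1}}.
\]
This vanishes for $Z=1$. It vanishes for $Z=H=(m\otimes1)(1\otimes m^*)$ too, because $p_t(1\otimes m)p_{a,1}=0$ by \eqref{eq:premet}. Clearly $G(E)\in\cJ_4$. Finally, $\xc{1\otimes m}\equiv p_a\xc{1\otimes m}$ modulo $\cJ_3$, so $G(I)\in\cJ_3$ by the first claim of Lemma \ref{lem:premet}.
\end{proof}

\subsection{Objects of types 56 and 27}

\begin{definition}\label{def:types}
Let $U$ be an object whose twist and dimension are invertible scalars, with $a\dim U=D\theta_U$ for some $D\in\cO$.

We say that $U$ is \emph{weakly of type $56$} if $D$ specializes to $D_{56}$, the eigenvalues of $U$ are $a,-1,at,a\mu$, the eigenspace $T_{a\mu}$ is a line whose double braiding with $U$ is $a$, and $\ptr(p_{a\mu})$ is a scalar.

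We say that $U$ is \emph{weakly of type $27$} if $D$ specializes to $D_{27}$, the eigenvalues of $U$ are $a,-1,a^2t$, and $\theta_U\theta_{U^*}=a^{-6}t^{-4}$.
\end{definition}

We write $t_U$ for the third eigenvalue. It is $t$ for an exceptional object, $at$ in type $56$, and $a^2t$ in type $27$. Put $\chi=\ptr/\dim U$, and let $\cA$ be the image of $\cO[B_3]$ in $\End(U^{\otimes3})$. In both types $\chi(\sigma)=a/D$. In type $27$ we also have $\chi(\sigma^{-1})=a^7t^4/D$, and we put $\cI=0$.

\begin{lemma}\label{lem:ideal}
Let $U$ be weakly of type $56$, and put $s=a\mu$ and $\varepsilon=p_s$. Then $\chi(\sigma^{-1})=s^2/D$ and $\chi(\varepsilon)=as^2/D^2$. The ideal of $\cA$ generated by $\varepsilon_2$ is $\cI=\cO[\sigma_1]\,\varepsilon_2\,\cO[\sigma_1]$, and $\Delta^2$ acts on it by $as^2$.
\end{lemma}

\begin{proof}
Since $T_s$ is invertible, $\varepsilon_2Z_1\varepsilon_2=\varphi\otimes\varepsilon$ for some $\varphi\in\End(U)$. Tracing out the last two strands, and using that $\ptr\varepsilon$ is a scalar, gives $\varphi=\chi(Z)$. By hypothesis $\Delta^2\varepsilon_2=as^2\varepsilon_2$. Now
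\[
\varepsilon_2\varepsilon_1\Delta=\varepsilon_2\Delta\varepsilon_2=s^2\chi(\sigma)\varepsilon_2 .
\]
Hence $\varepsilon_2\Delta=D\varepsilon_2\varepsilon_1$, and by conjugation $\Delta\varepsilon_2=D\varepsilon_1\varepsilon_2$. Computing $\varepsilon_2\Delta^{-1}\varepsilon_2$ and $\varepsilon_2\varepsilon_1\varepsilon_2$ gives the values of $\chi$.

It follows that $\cO[\sigma_1]\varepsilon_2$ is spanned by $\varepsilon_2$, $\sigma_1^{\pm1}\varepsilon_2$, and $\Delta\varepsilon_2$. This span is stable under $\Delta$, since $\Delta\sigma_1\varepsilon_2=as\,\sigma_1^{-1}\varepsilon_2$. As $\sigma_1$ and $\Delta$ generate $B_3$, it equals $\cA\varepsilon_2$. In the same way $\varepsilon_2\cA=\varepsilon_2\cO[\sigma_1]$.
\end{proof}

In both types, $\cA/\cI$ is a quotient of the cubic Hecke algebra with roots $a,-1,t_U$.

\begin{definition}
An object which is weakly of type $56$ or $27$ is \emph{of that type} if
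\begin{enumerate}
\item[(M)] the block with roots $\{a,t_U\}$ maps to zero in $\cA/\cI$.
\end{enumerate}
\end{definition}

The second and third models are of these types, for any lift $D\in\cO$ of $D_{56}$ or $D_{27}$. They satisfy (M) because $-(at_U)^3$ is not a power of $q$.

\begin{lemma}\label{lem:flag56}
Let $U$ be of type $56$ or $27$. Then $\id$, $p_{-1}$, $p_{t_U}$, and (in type $56$) $\varepsilon$ form a flag, with levels $0,1,2,3$. Moreover $p_{a,1}\cA p_{a,1}=p_{a,1}\cO[\sigma_2]p_{a,1}$.
\end{lemma}

\begin{proof}
Write $p=p_{a,1}$. Condition (F2) is clear, and (F3) for $\varepsilon$ is part of the definition. Modulo $\cI$, condition (M) shows that $p_{t_U,2}\,p$ lies in the block of size three. There $\Delta^2=a^2t_U^2$, so $c^2_{U,U\otimes U}$ acts on $p_{t_U,2}\,p$ by $a^2$. Since $\cI p\subset\cA\varepsilon_2p$, this is (F3) for $p_{t_U}$.

The module $p\cI p$ is spanned by $p\varepsilon_2p$. Modulo $\cI$, the idempotent $p$ has rank one in the blocks $\{a\}$, $\{a,-1\}$, $\{a,-1,t_U\}$, and is zero elsewhere. The elements $p$, $p\,p_{-1,2}\,p$, and $p\,p_{t_U,2}\,p$ form a triangular system for these three blocks, so it is enough to see that its diagonal entries are units.

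We check this over the residue field. If $p_{t_U,2}\,p$ vanished in the three-dimensional irreducible module, Lemma \ref{lem:hecke} would give $h(\sigma_1)=0$ there, which is false. If $p_{-1,2}\,p$ vanished in the two-dimensional one, the generators would have a common eigenvector. The same arguments apply to the dual modules. Since all these projections have rank one, the two triple products are nonzero.
\end{proof}

\subsection{The traces of the clasps}

The defining relations of all three types survive reversal of arrows, so Lemma \ref{lem:claspsexist} provides clasps. To show that they are nonzero, we prove that their traces are computed by elements of $\cO$ which we can specialize to the model.

\begin{proposition}\label{prop:nonzero}
Let $U$ be exceptional, of type $56$, or of type $27$, in a nonzero $F$-linear category. Then all its clasps for the eigenvalue $a$ are nonzero. In the restriction along $U$, each $\dim U_i/\dim U$ is an element of $\cO$, which specializes to the ratio $D^{(i)}_U/D_U$ of the corresponding model.
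\end{proposition}

\begin{proof}
We first work in any $\cO$-linear category. For $g\in\End(U^{\otimes(k+1)})$, consider the morphism $[g]$ with $k$ copies each of $x$ and $y$. Put $L[g]=[g\Omega_{k+1}]$, which is well defined by Lemma \ref{lem:slab}. By \eqref{eq:flfr} we have $Lf_l=f_rL$, up to a power of $a$. We will find $\cO$-modules $\cV_k$ of such morphisms with
\begin{equation}\label{eq:closure}
[\id]\in\cV_k,\qquad L\cV_k\subset\cV_k,\qquad\chi(\cV_k)\subset\cO[\id].
\end{equation}
Let $\cV_0$ be spanned by the identity, and let $\cV_1=\{[Z]:Z\in\cO[\sigma]\}$. These satisfy \eqref{eq:closure}.

In types $56$ and $27$, put $\cV_k=f_l^{k-1}\cV_1$. The last claim of Lemma \ref{lem:flag56} gives $f_r\cV_1\subset f_l\cV_1$. Hence $L\cV_k\subset f_r^{k-1}\cV_1\subset\cV_k$, and \eqref{eq:closure} holds.

For an exceptional object, put $e=m(x\otimes1)$ and $e'=(y\otimes1)m^*$. Also put $\bar x=\mathrm{cap}(x\otimes1)$ and $\bar y=(y\otimes1)\mathrm{cup}$. Up to units, the five morphisms $[1]$, $[\sigma]$, $[E]$, $[I]$, $[\sigma H]$ spanning $\cV_1$ are
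\[
f_l,\qquad xy,\qquad\bar y\bar x,\qquad e'e,\qquad ee' .
\]
We need one more morphism, $\Phi=[(1\otimes m^*)\sigma(1\otimes m)]$, which is $e'xye$ up to a unit. For $k\ge2$ put
\[
\cV_k=f_l^{k-1}\cV_1+\cO f_l^{k-2}\Phi .
\]

We claim that $f_r\cV_k\subset\cV_{k+1}$. The morphisms $xy$, $\bar y\bar x$, and $\Phi$ factor through powers of $\ell$, so $f_r$ acts on each as a multiple of $f_l$. Composing \eqref{eq:premet} with $x\otimes x\otimes1$ and $y\otimes1$ gives
\[
f_re\in\cO f_le+\cO\,xye+\cO\,e'x\bar x .
\]
Sliding the dots shows that $ye$ and $\bar xe'$ agree up to a unit, as do $\bar x\bar y$ and $f$. Also $e'e'\in\cO\bar yy$, because $(y\otimes y)H$ is a multiple of $y\otimes y$. Therefore
\[
f_re'e\in\cO f_le'e+\cO\Phi+\cO f_l\bar y\bar x,\qquad f_ree'\in\cO f_lee'+\cO f_lxy+\cO\Phi,
\]
and the claim follows.

By naturality of the twist, $L\Phi$ is a multiple of $[(1\otimes m^*)\sigma^3(1\otimes m)]$. By \eqref{eq:premet} this is a combination of $f_le'e$, $\Phi$, and $e'e'x\bar x$, so it lies in $\cV_2$. Together with the claim, this gives $L\cV_k\subset\cV_k$. The partial trace of $(1\otimes m^*)\sigma(1\otimes m)$ is the rotation of $\sigma^{-1}H$, so it lies in $\cO[\sigma]$. This completes the proof of \eqref{eq:closure}.

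Both $[P_{k+1}]$ and $[c^2_{U^{\otimes k},U}]$ are obtained from $[\id]$ by applying a polynomial in $L$. So there are $\tau_k,h_k\in\cO$ with
\[
\chi(P_{k+1})=\tau_kP_k,\qquad \chi(c^2_{U^{\otimes k},U})P_k=h_kP_k .
\]
Every step in the derivation of these identities was an $\cO$-linear consequence of the defining relations. Note that (M) is such a relation. In type $56$ it says that a lift of the block idempotent is killed by $\Delta^2-as^2$, which is zero on $\cI$ and invertible on that block. Hence $\tau_k$ and $h_k$ can be chosen to depend only on the type and on $D$.

In particular, the same identities hold in the model. There $P_{k+1}$ fixes a tensor power of the highest weight vector, so its image has nonzero dimension. Thus $\tau_k$ is a unit of $\cO$. In our $F$-linear category, the trace of $P_k$ is then the nonzero scalar $(\dim U)^k\tau_0\cdots\tau_{k-1}$.

Finally, \eqref{eq:flfr} shows that in the restriction
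\[
\sum_ia^{(2-i)k}\dim U_i=\mathrm{tr}(K_U^k)=h_k\dim U .
\]
This Vandermonde system is invertible over $\cO$. Comparing it with \eqref{eq:hopf} gives the last claim.
\end{proof}

\section{From $E_8$ to $E_6$}\label{sec:descent}

We first show that restriction supplies condition (M).

\begin{lemma}\label{lem:M}
Over $F$, let $U$ be exceptional or of type $56$. Suppose that in the restriction $U_1$ is weakly of type $56$ or $27$, respectively. Suppose also that $\theta_U$ and the twist of $U_0\otimes U_3$ are monomials in $a$ and $t$ with coefficient $+1$. Then $U_1$ satisfies \textup{(M)}.
\end{lemma}

\begin{proof}
Write $z=t_U$. By Proposition \ref{prop:restrict}(b), $U_2$ has a summand $Y$ with $U_0\otimes Y\cong T_z^{(2)}$ and $\theta'_Y=z^2\theta_U$. If $U$ is exceptional, the complement of $Y$ is $\one$, since $T_\mu^{(2)}\cong U_0$ and $T_{\mu^2}$ lies in layer $4$. In type $56$ the complement is zero, since $T_{a\mu}$ has weight $a$ and so lies in layer $3$.

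Suppose that (M) fails. The value $-(a^2z)^3$ of $\Delta^2$ on the offending block differs from its value on $\cI$, so this block occurs in $\cA$ itself. Hence $U_1\otimes T_z^{(2)}$ has a nonzero summand with double braiding $-(a^2z)^3/(az)^2=-a^4z$. The double braiding of $U_1$ with $U_0$ is $a$, so $U_1\otimes Y$ has a nonzero summand $B$ with double braiding $-a^3z$.

The twist of $B$ is a monomial with coefficient $-1$. So $B$ has no nonzero maps to $U_0\otimes U_3$, to $U_3\otimes U_0$, or to $U_1\otimes\one$. The maps from $B$ to layer $3$ therefore form the nonzero vector space
\[
\Hom(B,U_1\otimes Y)\oplus\Hom(B,Y\otimes U_1).
\]
Identify the two summands by $c'$. By triangularity, $\sigma$ acts by a matrix $\left(\begin{smallmatrix}0&-a^3z\\1&\delta\end{smallmatrix}\right)$. The operator $\delta$ is algebraic, because $\sigma+a^3z\sigma^{-1}=\delta\oplus\delta$. After extending scalars, an eigenvector of $\delta$ gives a $\sigma$-stable plane on which $\sigma$ has determinant $a^3z$.

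So $a^3z$ is a product of two eigenvalues of $U$. But apart from $a$, $-1$, and $z$, the eigenvalues have degree at least $3$ in $t$. The only products of degree $1$ in $t$ are $az$ and $-z$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:first}
Let $X$ be exceptional in a nonzero $F$-linear category. In the restriction along $X$, the object $W=X_1$ is of type $56$, its line $T_{a\mu}$ is $X_0$, and $W\cong W^*\otimes X_0$.
\end{proposition}

\begin{proof}
The restriction exists by Proposition \ref{prop:nonzero}. By Proposition \ref{prop:restrict}, $W$ has the required eigenvalues, its twist is $a^{-1}\theta_X$, and its $a\mu$-eigenspace is $T_\mu^{(2)}\cong X_0$. The double braiding of $W$ with $X_0$ is the weight of $W$, which is $a$. By Proposition \ref{prop:nonzero} and \eqref{eq:branch}, the constant
\[
\frac{a\dim W}{\theta'_W}=a\cdot\frac{\dim X_1}{\dim X}\cdot\frac{a\dim X}{\theta_X}
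\]
lies in $\cO$ and specializes to $D_{56}$.

Self-duality of $X$ gives $X_i^*\cong X_{4-i}$. The operators $e$ and $e'$ from the proof of Proposition \ref{prop:nonzero} map $X_i$ to $X_{i-2}$ and $X_{i+2}$. Multiplying \eqref{eq:crossing} by $\sigma$ expresses $f_r-f_l$ as a combination of $ee'$, $e'e$, $xy$, and $\bar y\bar x$, where the first two coefficients are nonzero. On $X_1$ only $ee'$ survives, and on $X_3$ only $e'e$ survives. On each of these objects $K-1$ is a nonzero scalar. So the components
\[
X_0\otimes X_3\longrightarrow X_1,\qquad X_1\longrightarrow X_0\otimes X_3
\]
of $m$ and $m^*$ are inverse to each other up to a nonzero scalar. This gives $W\cong W^*\otimes X_0$.

Finally, let $I'=(\pi_1\otimes\pi_1)I(\pi_1\otimes\pi_1)$. It factors through $X_0$, and the other eigenspaces of $W\otimes W$ have twists different from that of $X_0$. Hence $I'=n\,p_{a\mu}$ for some $n\in\End_{\cC'}(\one)$. By isotopy, $\ptr(I')$ is the composite $X_1\to X_0\otimes X_3\to X_1$ above, which is a nonzero scalar. The dimensions of $X_0$ and $X_1$ are nonzero scalars, so taking traces shows that $n$ is one too. Thus $\ptr(p_{a\mu})$ is a scalar, and $W$ is weakly of type $56$. Lemma \ref{lem:M} applies because $\theta_X=(at)^{-6}$ and $X_0\otimes X_3\cong W$.
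\end{proof}

\begin{proposition}\label{prop:second}
Restrict the resulting category along $W$, keeping the line $X_0$. Then $J=W_1$ is of type $27$. There is a line $\lambda$ with $c^2_{J,\lambda}=a^2$ such that the $a^2t$-eigenspace of $J\otimes J$ is isomorphic to $J^*\otimes\lambda$.
\end{proposition}

\begin{proof}
Write $\theta_W=a^{-1}\theta_X$ for the twist of $W$ before this restriction. The eigenvalues of $J$ and its constant $D$ are found as before. Since $X_0$ has weight $a$, the isomorphism $W\cong W^*\otimes X_0$ gives $W_{3-i}\cong W_i^*\otimes X_0$. By Proposition \ref{prop:restrict}, the $a^2t$-eigenspace is
\[
W_0\otimes W_2\cong J^*\otimes\lambda,\qquad\lambda=W_0\otimes X_0 .
\]
Both factors of $\lambda$ have double braiding $a$ with $J$.

The twists of $J$, $W_2$, and $X_0$ are $a^{-1}\theta_W$, $(at)^2\theta_W$, and $(a\mu)^2\theta_W^2$. Computing the twist of $W_2\cong J^*\otimes X_0$ gives
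\[
(at)^2\theta_W=\theta_{J^*}\cdot(a\mu)^2\theta_W^2\cdot a^{-1}.
\]
Hence $\theta_J\theta_{J^*}=t^2\mu^{-2}=a^{-6}t^{-4}$, and $J$ is weakly of type $27$. Lemma \ref{lem:M} applies because $W_0\otimes W_3\cong X_0$.
\end{proof}

\section{A spinor which cannot exist}\label{sec:end}

Suppose that the empty diagram is nonzero over $F$. The additive and idempotent completion of the skein category then contains an exceptional object, so Proposition \ref{prop:second} provides $J$ and $\lambda$. Restrict once more, along $J$. For the rest of the paper we work in the resulting nonzero category, and drop the primes from its braiding and twist. Write
\[
J=J_0\oplus S\oplus V,\qquad S=J_1,\quad V=J_2,\qquad\Lambda=J_0^*\otimes\lambda .
\]
By Propositions \ref{prop:restrict} and \ref{prop:nonzero}, the twists of $S$ and $V$ are scalars, $S$ has finitely many eigenvalues, and $\dim S$ is a nonzero scalar. Reading off weights gives
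\begin{equation}\label{eq:lines}
c^2_{S,\lambda}=c^2_{V,\lambda}=a^2,\qquad c^2_{S,\Lambda}=a,\qquad c^2_{V,\Lambda}=a^2 .
\end{equation}
Let $T\cong J^*\otimes\lambda$ be the $a^2t$-eigenspace of $J\otimes J$. Comparing weights, we find
\begin{equation}\label{eq:layers}
T^{(2)}\cong V^*\otimes\lambda,\qquad T^{(3)}\cong S^*\otimes\lambda,\qquad T^{(4)}\cong\Lambda .
\end{equation}
Since also $T^{(2)}\cong J_0\otimes V$, we get $V\cong V^*\otimes\Lambda$. In particular $\theta_{V^*}$ is a scalar. Since $\Lambda$ is a summand of $V\otimes V$, we have $c^2_{\Lambda,\Lambda}=a^4$.

\begin{lemma}\label{lem:exterior}
The clasps of $V$ for the eigenvalue $-1$ all exist and are nonzero.
\end{lemma}

\begin{proof}
Layer $4$ of $J\otimes J$ is just $V\otimes V$, so the old and new braidings agree there. Hence $V$ has eigenvalues $a$, $-1$, and $z=a^2t$, with $T_z\cong\Lambda$. By \eqref{eq:lines}, $\Delta^2$ acts on the image of $p_{z,2}$ by $(az)^2$. By \eqref{eq:blocks}, the only block with root $z$ which can act nontrivially on $V^{\otimes3}$ is the one of size three.

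The quotient of the cubic Hecke algebra by the other three blocks with root $z$ is the BMW algebra on three strands. The BMW algebras are defined by relations on at most three strands. So $\sigma/w$ defines an action of the BMW algebra on each $V^{\otimes k}$, with eigenvalues $w$, $-w^{-1}$, and $v^2w$.

The parameters $w$ and $v^2w$ are algebraically independent. In this case the BMW algebras are semisimple, and their Markov trace is nonzero on every minimal idempotent \cite{We}. In particular, they contain the antisymmetrizers $P_k$, which are the required clasps. Closing up $P_k$ shows that the ideal it generates on $2k$ strands contains $p_z^{\otimes k}$. This element acts as the projection onto $\Lambda^{\otimes k}\ne0$. So $P_k$ acts nontrivially.
\end{proof}

Define objects $S_j$ for $j\geq0$ by
\[
S_0=S,\qquad S_1=S^*\otimes\lambda,\qquad S_{j+2}=S_j\otimes\Lambda .
\]
The next lemma plays the role of the Clifford relations.

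\begin{lemma}\label{lem:clifford}
For each $j\ge0$ there are morphisms $\gamma_j\colon V\otimes S_j\to S_{j+1}$ and $\gamma_j'\colon S_{j+1}\to V\otimes S_j$ with
\[
c^2_{V,S_j}-a^{j+1}=\gamma_j'\gamma_j .
\]
\end{lemma}

\begin{proof}
Layer $3$ of $J\otimes J$ is $(S\otimes V)\oplus(V\otimes S)$. Let $\sigma$ be the old braiding on it. By triangularity, the entry of $h(\sigma)$ from $S\otimes V$ to itself is $c^2_{S,V}-a$. This factors through $T^{(3)}\cong S_1$, which gives the case $j=0$.

Transposing, we see that $c^2_{V^*,S^*}-a$ factors through $S_1^*$. Now tensor with $\Lambda$ and $\lambda$, using $V\cong V^*\otimes\Lambda$. By \eqref{eq:lines} this multiplies the double braiding by $a^{-1}\cdot a^2$. So $c^2_{V,S_1}-a^2$ factors through $S_1^*\otimes\Lambda\otimes\lambda\cong S_2$. The other cases follow by tensoring with powers of $\Lambda$.
\end{proof}

Let $A_k$ be the image of the antisymmetrizer on $V^{\otimes k}$.

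\begin{lemma}\label{lem:vanish}
For all sufficiently large $n$, and for $j=0,1$, the morphism
\[
A_{2n+1}\otimes S_j\longrightarrow S_{j+2n+1}
\]
obtained by composing $\gamma_j,\dots,\gamma_{j+2n}$ is zero.
\end{lemma}

\begin{proof}
Put $Z_n=A_{2n+1}\otimes\Lambda^{-n}$. By duality, the two morphisms correspond to morphisms
\[
S\otimes S\to Z_n^*\otimes\lambda,\qquad Z_n\otimes\lambda\otimes\Lambda^{-1}\to S\otimes S .
\]
The twist of $S\otimes S$ satisfies a fixed polynomial.

The full twist braid acts trivially on $A_k$, so the twists of $A_k$ and $A_k^*$ are $\theta_V^k$ and $\theta_{V^*}^k$. The double braidings among the $n$ copies of $\Lambda^{-1}$ contribute $a^{2n(n-1)}$ to the twist of $Z_n$. Those between $A_{2n+1}$ and $\Lambda^{-n}$ contribute $a^{-2n(2n+1)}$. The same holds for $Z_n^*$. So each of the two objects depending on $n$ has a scalar twist of the form $\zeta_0\,\zeta_1^n\,a^{-2n^2}$, with $\zeta_0,\zeta_1\in F^\times$ independent of $n$.

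Since $a$ is not a root of unity, such a sequence takes each value at most twice. For large $n$ it avoids the roots of the fixed polynomial, and the morphisms vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:slab} to $V$ with $\kappa=-1$. By Lemma \ref{lem:exterior}, the element $f$ is not nilpotent. Since $\kappa^2=1$, we have $f_l=f_r$ on $\ell$, so omitting $\ell$ introduces no constants in what follows.

Put $\xi_j=\gamma_j(x\otimes1)$ and $\eta_j=(y\otimes1)\gamma_j'$. By Lemma \ref{lem:clifford} and \eqref{eq:flfr},
\[
\eta_j\xi_j=f_r-a^{j+1}f_l\quad\text{on }S_j .
\]
Choose $n$ as in Lemma \ref{lem:vanish}. Since $x^{\otimes k}$ factors through $A_k$, we have $\xi_{2n}\cdots\xi_0=0$ and $\xi_{2n+1}\cdots\xi_1=0$. Compose these with the corresponding $\eta_j$. By naturality of $f_l$ and $f_r$, we obtain
\[
\prod_{j=1}^{2n+1}(f_r-a^jf_l)=0\ \text{ on }S,\qquad\prod_{j=2}^{2n+2}(f_r-a^jf_l)=0\ \text{ on }S^*\otimes\lambda .
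\]
On $\lambda$ we have $f_r=a^2f_l$. So the second identity says that $\prod_{j=0}^{2n}(f_r-a^jf_l)=0$ on $S^*$. Its transpose is
\[
\prod_{j=0}^{2n}(f_l-a^jf_r)=0\ \text{ on }S .
\]

We now have two homogeneous polynomials in $f_l$ and $f_r$ which vanish on $S$. As polynomials in $f_r/f_l$, their roots are respectively positive and nonpositive powers of $a$, so they are coprime. Hence $f_l^N=0$ on $S$ for some $N$. Taking the trace gives $f^N\dim S=0$. As $\dim S$ is a nonzero scalar, $f$ is nilpotent. This is a contradiction.
\end{proof}

\begin{remark}
On the $E_8$ curve the argument stops at Lemma \ref{lem:exterior}. There $V$ is the vector representation of $\mathfrak{so}_{10}$, and its eleventh exterior power is zero.
\end{remark}

\begin{remark}
We showed that the constants $\tau_k$ are nonzero without computing them. So the proof does not give an explicit polynomial $\Pi$ in Corollary \ref{cor:main}, and it does not determine the full list of curves on which the relations are consistent. The values computed in \cite{MST} for the individual exceptional groups are unaffected, since they use the relations only on the corresponding curves.
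\end{remark}

\end{document}
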